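\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-persistence of solitary water waves]{Normally elliptic singular perturbations and non-persistence of solitary water waves of finite amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider steady water waves of finite depth with small surface tension $\beta$. This is a singular perturbation of the gravity wave problem whose fast directions are oscillatory. We first show that every wave on the principal branch of solitary gravity waves, whatever its amplitude, has a positive Fourier transform and a single nearest singularity above the surface. We then prove that none of these homoclinic orbits persists: for all small $\beta>0$, a fixed uniform neighborhood of the wave contains no solitary wave. Moreover, nearby waves with a localized core carry ripples of size at least $e^{-(\Sigma+o(1))/\beta}$, where $\Sigma$ is an explicit integral of the gravity wave.
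\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Consider a system with two time scales,
\[
\dot x=F(x,y,\ep),\qquad \ep\dot y=G(x,y,\ep),
\]
whose slow limit has a homoclinic orbit. If the fast motion is hyperbolic, a slow manifold survives and the persistence of the orbit is a regular perturbation problem \cite{Fe79}. If the fast motion is oscillatory, the perturbation is called normally elliptic. Lu and Zeng \cite{LZ} constructed invariant manifolds for such systems in infinite dimensions. In the conservative case they showed that the orbit survives as an orbit homoclinic to the \emph{center manifold}. Whether it survives as an orbit homoclinic to the \emph{steady state} is a different question. In analytic systems it is decided by exponentially small terms, and the answer depends on the system \cite{BGP,BGLP,GGSZ,Lo00}.

The classical instance of this question comes from water waves. With the horizontal coordinate as time, a solitary gravity wave is a homoclinic orbit. Such waves exist from small amplitude \cite{FH54,Be77} up to the wave of extreme form \cite{AT81}. Real water also has a small surface tension: at a depth of ten centimeters the Bond number is below $10^{-3}$. It adds a pair of fast oscillatory directions, the capillary ripples. Does the solitary wave survive?

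The rigorous results we know of on this question all concern small amplitudes. For Bond number less than $\frac13$ and Froude number slightly above $1$, there are waves homoclinic to periodic ripples \cite{Be91,Su91,IK92}, and the ripples can be exponentially small \cite{SS93,Lo00}. Sun \cite{Su99} proved that the ripples cannot vanish when the amplitude is small and the Bond number is close to $\frac13$, where the problem is near the fifth order KdV equation treated in \cite{HM89,AM91}. Computations suggest that they never vanish \cite{CVL02}. (Waves of depression for strong surface tension \cite{AK89} and the case without gravity \cite{IPTT} are different regimes.) At finite amplitude and small surface tension, ripples on gravity waves have been studied by formal asymptotics \cite{LH63,CV02,ST22}.

Our main result answers the question at finite amplitude: \emph{no wave on the principal branch of solitary gravity waves persists under small surface tension.} The neighborhood that we exclude is measured by the supremum norm of the velocity and does not depend on the surface tension. We assume no symmetry, no rate of decay and no uniform bound on derivatives. We also bound the ripples from below.

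There are three difficulties. First, the unperturbed orbit is not explicit, and its complex singularities must be located. Two singularities at the same height could emit ripples that cancel, as happens in \cite{BGP}. We rule this out by showing that positivity of the Fourier transform propagates along the whole branch. Second, the spatial evolution is ill-posed and the fast frequency depends on the slow variables, so the theory of \cite{LZ} does not apply. Instead we continue the flow across the free surface, where it solves a fast--slow system of two ordinary differential equations with a delay. Third, a Stokes constant must be shown not to vanish. Here this reduces to the divergence of one power series, whose coefficients turn out to be positive.

Several of the ideas have earlier sources. Continuation across the surface by an ODE is due to Lewy \cite{Le52}. The square root singularity of gravity waves was predicted by Grant \cite{Gr73}. The closest rigorous work on it, and on positivity of Fourier coefficients, is that of Plotnikov and Toland \cite{PT02} for periodic waves on deep water. The passage to an inner equation follows Kruskal and Segur \cite{KS91}. The phase $\int q\,d\xi$ and the inner scaling used below appear formally in \cite{CV02,ST22}, and a recursion of one sign is used for a model equation in \cite{HM89}.

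Section \ref{S:frame} contains the framework and the main results. The fast--slow system is studied in Section \ref{S:paths} and applied to the decay of solitary waves in Section \ref{S:decay}. Section \ref{S:gravity} describes the unperturbed homoclinic orbits, and Section \ref{S:homo} proves that they break. Waves of small amplitude, from which the branch starts, are treated in the Appendix.

\section{Framework and main results}\label{S:frame}

We consider two-dimensional irrotational flow over a flat bottom, in a frame moving with the wave. Lengths are scaled by the depth $d$ and velocities by the speed $c$ of the uniform flow. The complex potential $\xi=x+iy$ ranges over
\[
S=\{-1\le y\le0\}.
\]
Let $z(\xi)$ be the physical position and $Z=z'$, so that $1/Z$ is the complex velocity. The parameters are $\alpha=gd/c^2$, the inverse square of the Froude number, and $\beta$, the coefficient of surface tension divided by $dc^2$ and by the density. On the surface $y=0$ we write
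\[
Z=q^{-1}e^{i\theta},\qquad \eta(x)=\int_{-1}^0\Re Z(x+iy)\,dy-1 .
\]
Thus $q$ is the speed, $\theta$ the inclination and $\eta$ the elevation. A \emph{steady wave} is a triple $(Z,\alpha,\beta)$ with $0<\alpha<1$ and $\beta\ge0$ such that
\begin{enumerate}
\item[(A1)] $Z\in C^1(S)$ is holomorphic in the interior and positive on $y=-1$, and $Z$, $1/Z$ are bounded;
\item[(A2)] Bernoulli's law holds on $y=0$:
\begin{equation}\label{E:B}
q^2+2\alpha\eta-2\beta q\theta_x=1 .
\end{equation}
\end{enumerate}
It is \emph{solitary} if $Z\not\equiv1$ and $Z\to1$ uniformly as $|x|\to\infty$. It is \emph{even} if $Z(-\bar\xi)=\overline{Z(\xi)}$. We write $\|\cdot\|$ for the supremum norm on $S$ and $\wh\eta(k)=\int\eta e^{-ikx}dx$.

Let $\mathcal G$ be the set of even solitary waves with $\beta=0$, with the distance $\|Z-\wt Z\|+|\alpha-\wt\alpha|$. Evenness is no restriction for gravity waves \cite{CS88}. The \emph{principal branch} $\mathcal C$ is the connected component of $\mathcal G$ that contains the small waves of KdV type (see the Appendix). It extends to waves with arbitrarily small speed at the crest \cite{AT81}.

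\begin{theorem}\label{T:main}
For every $(Z_0,\alpha_0)\in\mathcal C$ there exists $\delta>0$ such that no solitary wave $(Z,\alpha,\beta)$ satisfies
\begin{equation}\label{E:near}
0<\beta<\delta,\qquad \|Z-Z_0\|+|\alpha-\alpha_0|<\delta .
\end{equation}
\end{theorem}

The proof rests on the following description of the gravity waves.

\begin{theorem}\label{T:gravity}
Every wave in $\mathcal C$ satisfies $\wh\eta(k)>0$ for all $k\in\R$. There exists $\sigma\in(0,\infty)$ such that $\eta$ is holomorphic in $|y|<\sigma$. Its only singularities on the boundary of this strip are square root branch points at $\pm i\sigma$, where $2\alpha\eta=1$.
\end{theorem}

For $(Z_0,\alpha_0)\in\mathcal C$ define
\begin{equation}\label{E:Sigma}
\Sigma=\int_0^\sigma\sqrt{1-2\alpha_0\eta_0(iy)}\,dy>0 .
\end{equation}

\begin{theorem}\label{T:ripple}
Let $(Z_0,\alpha_0)\in\mathcal C$ and $\ep,\mu,M>0$. There exists $\delta>0$ with the following property. If a steady wave satisfies \eqref{E:near} and
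\begin{equation}\label{E:loc}
|Z(\xi)-1|\le Me^{-\mu|x|}+a\quad\text{on }S
\end{equation}
for some $a\ge0$, then $a>e^{-(\Sigma+\ep)/\beta}$.
\end{theorem}

\begin{rem}
Theorems \ref{T:main} and \ref{T:ripple} hold for any wave in $\mathcal G$ with $\wh\eta\ge0$. We do not know whether $\mathcal G$ has components other than $\mathcal C$. The number $\delta$ is uniform on compact subsets of $\mathcal C$; we claim no uniformity at the two ends of the branch. Formal asymptotics indicate that $\Sigma$ is the exact rate, but we prove only the lower bound.
\end{rem}

Throughout, $C$ denotes a constant that may change from line to line. It is independent of $\beta$ unless indicated.

\section{The singular system along complex paths}\label{S:paths}

Reflection in the bottom extends $Z$ to $-2\le y\le0$. The function
\[
W(\xi)=Z(\xi-2i)
\]
is then holomorphic in $0<y<2$ and equals $\bar Z$ on the real axis. On that axis let
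\[
R=e^{-i\theta},\qquad A=1-2\alpha\eta,\qquad\text{so that}\quad q=R/W,\quad Z=W/R^2 .
\]
Equation \eqref{E:B} and the identity $\eta_x=\Im Z=(Z-W)/2i$ become
\begin{equation}\label{E:sys}
i\beta R'=\frac12\Big(\frac{R^2}W-WA\Big),\qquad A'=i\alpha W\big(R^{-2}-1\big).
\end{equation}
We regard \eqref{E:sys} as an ODE in the complex variable $\xi$, with coefficient $W$. Where $R\neq0$ it has unique local solutions. This includes real points, where one works in upper half-discs. When $(R,A)$ is continued above the axis, $W/R^2$ continues $Z$ by Morera's theorem, and so $W$ becomes known two units higher. The singular limit $\beta=0$ is
\begin{equation}\label{E:lim}
R=W\sqrt A,\qquad A'=F(A,W):=i\alpha\Big(\frac1{AW}-W\Big).
\end{equation}

The fast linearized solutions of \eqref{E:sys} have modulus about $\exp(\beta^{-1}\Im\int q\,d\xi)$, so they grow upward and decay downward. We therefore continue solutions in the following order.

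\smallskip\noindent{\bf Continuation scheme.} Suppose $W$ is known between the real axis and a curve $y=Y(x)>0$, for $x_0\le x\le x_1$. Continue the solution upward for $x$ near $x_1$, then to the left along the curve, and then down each vertical segment. If all these continuations exist, local uniqueness shows that they form one holomorphic solution in the region. Its trace on the real axis solves \eqref{E:sys} and agrees with the original solution near $x_1$, hence on all of $[x_0,x_1]$.

\smallskip
We need one estimate for each of the three steps. Let
\[
E(x)=\max_{-1\le y\le0}|Z(x+iy)-1| .
\]
Fix $\beta\ge0$ and $h>0$, and apply Gronwall's inequality on vertical lines, in steps of height $2$. Over any interval on which $E$ is small enough, the solution extends to height $h$ and
\begin{equation}\label{E:gron}
|Z-1|+|R-1|+|A-1|\le C_{\beta,h}E(x).
\end{equation}
The first lemma gives the dependence on $\beta$.

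\begin{lemma}\label{L:up}
Given $h>0$ and $0<\ep<1$, there exists $C$ such that the following holds for small $\beta>0$. If $E\le a$ on an interval and $ae^{(1+\ep)h/\beta}\le C^{-2}$, then over this interval the solution extends to height $h$, and
\[
|Z-1|+|R-1|+|A-1|\le Cae^{(1+\ep)y/\beta}.
\]
\end{lemma}

\begin{proof}
On a vertical line, $\beta R_y=(R-1)-(W-1)-\frac12(A-1)$ up to quadratic terms, and $|A_y|\le C|R-1|$. While the solution is close to $1$, the quantity $G=|R-1|+|A-1|/\ep$ therefore satisfies
\[
\beta G_y\le(1+\ep)G+2|W-1| .
\]
For $y\le2$ we have $|W-1|\le a$, which gives the bound. On each later interval of length $2$, the previous step gives $|W-1|\le Cae^{(1+\ep)(y-2)/\beta}$, and the bound follows again.
\end{proof}

\begin{lemma}\label{L:tail}
For $\mu>0$ there exist $C,K,\gamma_0>0$ with the following property. Let $0<\beta,\gamma\le\gamma_0$ and $w(x)=\gamma e^{-\mu(x-x_0)}$. Let $\Gamma$ be a $C^1$ curve $y=Y(x)$, $x_0\le x\le x_1$, on which
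\[
Kw\le Y'\le1,\qquad |W-1|+|W'|+|W''|\le w .
\]
Suppose $|R-1|+|A-1|+|W-1|\le\gamma_1w(x_1)$ at the right end of $\Gamma$, with $\gamma_1\le1$. Then the solution continues along all of $\Gamma$, and
\[
|A-1|\le Cw,\qquad |R-W\sqrt A|\le C(\beta+\gamma_1)w .
\]
\end{lemma}

\begin{proof}
Let $r=R-W\sqrt A$. We work on a maximal interval ending at $x_1$ on which $|A-1|+|r|\le C_1w$. The constants $C$ below do not depend on $C_1$, provided $\gamma_0$ is small in terms of $C_1$.

We have $A'=F(A,W)+F_1r$ with $F_1=-2i\alpha+O(C_1w)$. Hence
\[
r'=-\frac i\beta\Lambda r-g,\qquad g=W'\sqrt A+\frac{WF}{2\sqrt A},
\]
where
\[
\Lambda=\Lambda_0+\frac r{2W}+O(\beta C_1w),\qquad \Lambda_0=\sqrt A-\alpha\beta .
\]
Both $g$ and $(g/\Lambda_0)'$ are $O(C_1w)$. The corrected variable $\rho=r-i\beta g/\Lambda_0$ satisfies
\[
\rho'=-\frac i\beta\Lambda\rho+\Big(\frac\Lambda{\Lambda_0}-1\Big)g-i\beta\Big(\frac g{\Lambda_0}\Big)' .
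\]
Along $\Gamma$ we have $\xi_x=1+iY'$. If $K$ is large in terms of $C_1$, then
\[
\Re(-i\Lambda\xi_x)\ge\tfrac12Y'-CC_1w\ge0 .
\]
Therefore $-|\rho|_x\le CC_1w(|\rho|+\beta)$. Integrating from $x_1$ gives
\[
|r|\le C(\gamma_1+\beta C_1)w .
\]
Next, $A'=-i\alpha(A-1)+O(w+|r|+C_1^2w^2)$ and $\Re(-i\alpha\xi_x)=\alpha Y'\ge0$. Integrating from $x_1$ again,
\[
|A-1|+|r|\le C(1+\beta C_1+\gamma C_1^2)w .
\]
For $C_1=6C$ and $\gamma_0$ small, the right side is at most $\frac12C_1w$. So the maximal interval is $[x_0,x_1]$.
\end{proof}

\begin{lemma}\label{L:down}
Let $(R_0,A_0)$ solve \eqref{E:lim}, with data $(W_0,\alpha_0)$, along a $C^1$ path $\xi(t)$, $0\le t\le1$. Assume that $|\dot\xi|$, $|R_0|^{\pm1}$, $|W_0|^{\pm1}\le C_0$, and that the path is descending:
\[
\Im(q_0\dot\xi)\le-1/C_0,\qquad q_0=R_0/W_0 .
\]
For a solution of \eqref{E:sys} with $\beta>0$ starting at $\xi(0)$, let
\[
\Delta=\big(|R-R_0|+|A-A_0|\big)\big|_{t=0}+\sup_t\big(|W-W_0|+\beta|\dot R_0|+|\alpha-\alpha_0||R_0-1|\big).
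\]
If $\Delta$ is small in terms of $C_0$, the solution continues along the path, and $|R-R_0|+|A-A_0|\le C\Delta$.
\end{lemma}

\begin{proof}
As long as $u=|R-R_0|$ and $v=|A-A_0|$ are small,
\[
\beta\dot u\le-\frac u{2C_0}+C(v+\Delta),\qquad \dot v\le C(u+\Delta).
\]
The first inequality gives $u(t)\le C(\Delta+\max_{[0,t]}v)$. Gronwall's inequality applied to the second completes the proof.
\end{proof}

We apply Lemma \ref{L:down} both about a gravity wave and about the uniform flow $R_0=A_0=W_0=1$. In the latter case the last two terms in $\Delta$ vanish.

\section{Decay to the steady state}\label{S:decay}

In this section we show that solitary waves decay exponentially, uniformly as $\beta\to0$. Let $\lambda(\alpha)\in(0,\frac\pi2)$ solve $\lambda\cot\lambda=\alpha$. The linearization of \eqref{E:B} at $Z=1$ is
\begin{equation}\label{E:lin}
\Re u-\alpha\int_{-1}^0\Re u\,dy+\beta\,\partial_x\Im u=0\quad\text{on }y=0 .
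\end{equation}

\begin{lemma}\label{L:liou}
Let $0<\mu<\lambda(\alpha)$. Suppose $u$ is holomorphic and $O(e^{\mu|x|})$ in a horizontal strip containing $S$ in its interior, is real on $y=-1$, and solves \eqref{E:lin}. If $\beta=0$, then $u=0$. If $\beta>0$, then $u=b\cos(k_0(\xi+i)+\varphi)$ with $b,\varphi\in\R$ and $k_0>0$.
\end{lemma}

\begin{proof}
Since $\mu<\frac\pi2$, the function $u$ is determined by $\tau=\Re u|_{y=0}$, and \eqref{E:lin} reads
\[
m(D)\tau=0,\qquad m(k)=1-(\alpha+\beta k^2)\frac{\tanh k}k,\qquad D=-i\partial_x .
\]
In $|\Im k|<\frac\pi2$ the zeros of $m$ are those of
\[
\frac{k\coth k-\alpha-\beta k^2}{k^2}=\frac{1-\alpha}{k^2}+\sum_{j\ge1}\frac2{k^2+j^2\pi^2}-\beta .
\]
As a function of $k^2$, the right side has only real zeros and is strictly decreasing between its poles. Hence in $|\Im k|<\lambda(\alpha)$ there is no zero if $\beta=0$, and there are exactly two simple zeros $\pm k_0\in\R$ if $\beta>0$.

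Let $m_1=m$ in the first case and $m_1=m/(k^2-k_0^2)$ in the second. Then $m_1^{\pm1}$ are holomorphic and of polynomial growth in a strip $|\Im k|\le\mu'$ with $\mu'>\mu$. So $m_1(D)$ is invertible on functions all of whose derivatives are $O(e^{\mu|x|})$. It follows that $\tau=0$ or $\tau''+k_0^2\tau=0$, respectively.
\end{proof}

\begin{lemma}\label{L:exp}
Every solitary wave satisfies $E(x)=O(e^{-\mu|x|})$ for each $\mu<\lambda(\alpha)$.
\end{lemma}

\begin{proof}
By the Cauchy--Riemann equations, $\frac d{dx}\int_{-1}^0\Re Z^{-1}dy=-q\sin\theta$. Multiplying \eqref{E:B} by $\eta_x=q^{-1}\sin\theta$ and integrating from infinity, we obtain the conservation of flow force:
\begin{equation}\label{E:force}
\int_{-1}^0\Re\frac{(Z-1)^2}Z\,dy-\alpha\eta^2+2\beta(1-\cos\theta)=0 .
\end{equation}
Suppose $e^{\mu x}E(x)$ is unbounded for $x\ge0$. Let $x_j$ maximize $E(x)e^{\mu\min(x,j)}$ over $x\ge0$. Then $x_j\to\infty$, and $E(x)\le E(x_j)e^{\mu|x-x_j|}$ for $x\geq0$. By \eqref{E:gron} and reflection, a subsequence of $(Z(\xi+x_j)-1)/E(x_j)$ converges to some $u\ne0$ as in Lemma \ref{L:liou}.

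For $\beta=0$ this is a contradiction. For $\beta>0$, choose $x$ with $k_0x+\varphi=0$. On that vertical segment $u=b\cosh k_0(y+1)$ is real, and \eqref{E:force} gives in the limit
\[
\int_{-1}^0u^2dy=\alpha\Big(\int_{-1}^0u\,dy\Big)^2 .
\]
Since $\alpha<1$, this contradicts the Cauchy--Schwarz inequality. The case $x\le0$ is symmetric.
\end{proof}

\begin{prop}\label{P:unif}
Let $0<\mu<\lambda(\alpha_0)$. There exist $\delta_1,\delta_2>0$ such that every solitary wave with $\beta+|\alpha-\alpha_0|\le\delta_2$ and $E\le\delta_2$ on $[L,\infty)$ satisfies
\[
E(x)\le\delta_1e^{-\mu(x-L)}\qquad\text{for }x\ge L .
\]
The same holds on half-lines extending to the left.
\end{prop}

\begin{proof}
Fix a small $\delta_1$, and suppose the claim fails for a sequence of waves $Z_n$ with $\delta_2\to0$. By Lemma \ref{L:exp}, the function $x_0\mapsto\sup_{x\ge x_0}e^{\mu(x-x_0)}E_n(x)$ is continuous and tends to $0$. So it equals $\delta_1$ at some $x_0\ge L$, and we translate this point to $0$. The supremum is attained at some $x_n$, and $x_n\to\infty$ because $E_n(x_n)\le\delta_2$.

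We claim that $Z_n$ extends to $x\ge1$, $0\le y\le\frac14$, with
\[
|Z_n-1|\le C\delta_1e^{-\mu x}.
\]
For $\beta_n=0$ this is \eqref{E:gron}. For $\beta_n>0$ we use the continuation scheme with $Y=\frac12-\frac14e^{-\mu(x-1)/2}$. By Cauchy's estimates, Lemma \ref{L:tail} applies with $w=C\delta_1e^{-\mu x}$ if $\delta_1$ is small. Its condition at the right end holds for all large $x_1$, by \eqref{E:gron} and Lemma \ref{L:exp} with an exponent larger than $\mu$. Lemma \ref{L:down} about the uniform flow then gives the claim.

A subsequence of $(Z_n(\xi+x_n)-1)/E_n(x_n)$ therefore converges to a nonzero $u=O(e^{-\mu x})$. It solves \eqref{E:lin} with $\alpha=\alpha_0$ and $\beta=0$, which contradicts Lemma \ref{L:liou}.
\end{proof}

\section{The unperturbed homoclinic orbits}\label{S:gravity}

In this section $\beta=0$. We use the following form of Pringsheim's theorem \cite[Theorem 7.1.1]{Lu70}. If $\wh\eta\ge0$ is even and $\eta$ continues holomorphically to a neighborhood of the segment $[-iy_1,iy_1]$, where $y_1\geq0$, then $\int\wh\eta\cosh(ky)\,dk<\infty$ for some $y>y_1$.

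\begin{prop}\label{P:sing}
Let $(Z,\alpha)\in\mathcal G$ and $\wh\eta\ge0$. Then $\wh\eta>0$, and there exists $\sigma\in(0,\infty)$ such that the following hold.
\begin{enumerate}
\item $Z$ is holomorphic and nonzero in $-2-\sigma<y<\sigma$. The function $\eta$ is holomorphic in $|y|<\sigma$ and continuous in $|y|\le\sigma$.
\item The function $q=\sqrt A$ is strictly decreasing on $[0,i\sigma]$, and $q(i\sigma)=0$. Moreover, $\Re q(x+iy)>q(iy)$ for $x\ne0$, $0\le y\le\sigma$.
\item $A$ continues holomorphically, without vanishing, across every point of $y=\sigma$ other than $i\sigma$. Near $i\sigma$ the inverse function $\xi(A)$ is holomorphic at $A=0$, and
\begin{equation}\label{E:sqrt}
\sigma+i\xi=\frac{W_*}{2\alpha}A^2+O(A^3),\qquad W_*=W(i\sigma)>0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tau=\log|Z|$ on the surface, and let $f(\zeta)=\log Z(\zeta-i)$, which is real for real $\zeta$. The equations are
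\begin{equation}\label{E:cone}
\tau=-\tfrac12\log(1-2\alpha\eta),\qquad f=\frac1{\cosh D}\,\tau,\qquad \eta=\frac{\sinh D}D\,(e^f-1).
\end{equation}
We have $|\eta|\le\eta(0)<1/(2\alpha)$, and the Taylor series in \eqref{E:cone} have positive coefficients. Hence $\wh\tau,\wh f\ge0$, and $\wh\eta\ge c(k)\,\wh\eta*\wh\eta$ with $c(k)>0$. The open set $\{\wh\eta>0\}$ is thus nonempty, symmetric and closed under addition, so it is $\R$.

Let $\sigma$ be the supremum of those $y$ for which
\[
\eta(iy)=\frac1{2\pi}\int\wh\eta\cosh(ky)\,dk<\frac1{2\alpha}.
\]
By \eqref{E:lim} and Schwarz reflection, $A$ is holomorphic near $0$. Hence $\sigma>0$. Clearly $\sigma<\infty$. By monotone convergence, $\eta$ is continuous in $|y|\le\sigma$, and there
\begin{equation}\label{E:ridge}
|\eta(x+iy)|<\eta(iy)\le\frac1{2\alpha}\qquad(x\ne0).
\end{equation}
The first two equations of \eqref{E:cone} show that $\wh\tau\cosh(ky)$ is integrable for $|y|<\sigma$, and that $f$ is holomorphic in $|\Im\zeta|<\sigma+1$. This proves (1).

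In particular, $W$ is holomorphic and nonzero for $0\le y<\sigma+2$. By \eqref{E:lim}, $A$ continues across every point of $y=\sigma$ at which it does not vanish. By \eqref{E:ridge} this includes all points with $x\ne0$. If $A(i\sigma)$ were positive, Pringsheim's theorem would contradict the definition of $\sigma$. So $A(i\sigma)=0$. Now (2) follows from \eqref{E:ridge}, because $1-q=1-\sqrt{1-2\alpha\eta}$ is a power series in $\eta$ with positive coefficients.

Finally, the inverse function along the imaginary axis solves
\begin{equation}\label{E:inv}
\frac{d\xi}{dA}=\frac{AW(\xi)}{i\alpha(1-AW(\xi)^2)} .
\end{equation}
This equation is regular at $(A,\xi)=(0,i\sigma)$, which gives \eqref{E:sqrt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gravity}]
By Proposition \ref{P:sing}, it suffices to prove $\wh\eta\ge0$ on $\mathcal C$. This holds for the small waves by Lemma \ref{L:small}. It is a closed condition, since positive definiteness passes to uniform limits. We show that it is also open in $\mathcal G$.

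Let $(Z,\alpha)$ satisfy it, and let $(\wt Z,\wt\alpha)\in\mathcal G$ be close to $(Z,\alpha)$. By Proposition \ref{P:unif}, such waves decay exponentially with uniform constants. Hence $\wh{\wt\eta}$ is uniformly close to $\wh\eta$, and it is positive on any given compact set once the waves are close enough. It remains to treat large $k$.

Apply continuous dependence for \eqref{E:lim} on vertical lines, in steps of height $2$, and use \eqref{E:gron} for large $|x|$. This shows first that $\wt W$ is close to $W$ for $0\le y\le\sigma+1$. It then shows that, outside a small neighborhood of $i\sigma$, the function $\wt A$ extends to a fixed height $\sigma+h>\sigma$, with uniform exponential decay.

Near $i\sigma$ we use \eqref{E:inv}. Its solution $\wt\xi(A)$ is close to $\xi(A)$ on a fixed disc about $A=0$, and it is imaginary for real $A$ because the wave is even. So $\wt\xi(0)=i\wt\sigma$ with $\wt\sigma$ close to $\sigma$, and the analogue of \eqref{E:sqrt} holds uniformly. Altogether, for $h$ small, $\wt\eta$ is holomorphic in the strip $0\le y\le\sigma+h$ slit along $[i\wt\sigma,i(\sigma+h)]$. Near the slit,
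\[
\wt\eta=\frac1{2\wt\alpha}-\wt c\,(\wt\sigma+i\xi)^{1/2}+O(|\wt\sigma+i\xi|),
\]
with $\wt c$ bounded below by a positive constant. Shifting the contour upward, we find for large $k>0$
\[
\int\wt\eta\,e^{ikx}dx=e^{-\wt\sigma k}\Big(2\wt c\int_0^\infty\sqrt t\,e^{-kt}dt+O(k^{-2})\Big),
\]
uniformly in the wave. This is positive for $k$ beyond a fixed bound.
\end{proof}

\section{Normally elliptic perturbations of the solitary wave}\label{S:homo}

We prove Theorem \ref{T:ripple} by contradiction. From now on $Z,R,A,W,q,\alpha$ refer to the gravity wave. Suppose there are steady waves $(Z_n,\alpha_n,\beta_n)$ with $0<\beta_n\to0$, $\alpha_n\to\alpha$, $\|Z_n-Z\|\to0$ and
\begin{equation}\label{E:contra}
|Z_n-1|\le Me^{-\mu|x|}+e^{-(\Sigma+\ep)/\beta_n}\quad\text{on }S .
\end{equation}
We will continue $Z_n$ towards $i\sigma$ from the right and from the left. In the limit this produces a solution of an inner equation on a sector that is too wide.

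\subsection{Continuation towards the singularity}

For $0\le y\le\sigma$ define the level function
\[
\ell(\xi)=\Im\int_0^\xi q\,d\xi=\int_0^y\Re q(x+it)\,dt,
\]
and for $x\geq0$ let $\ell_*(x)=\inf_{x'\ge x}\ell(x'+i\sigma)$. By Proposition \ref{P:sing}, $\ell$ increases strictly with $y$. By \eqref{E:gron}, $q-1$ and $W-1$ are $O(e^{-\mu|x|})$ for large $|x|$, so $\ell(x+iy)\to y$ as $|x|\to\infty$. Since $\sigma>\Sigma$, part (2) of the proposition gives
\[
\ell_*(0)=\Sigma,\qquad \ell_*(x)>\Sigma\quad\text{for }x>0 .
\]
It also gives
\begin{equation}\label{E:kappa}
\ell(\xi-i)\le\ell(\xi)-\kappa\quad\text{for }1\le y\le\sigma,\qquad \kappa:=\int_{\max(0,\sigma-1)}^\sigma q(it)\,dt>0 .
\end{equation}

Set
\[
L_n=\frac{\Sigma+\ep}{\mu\beta_n},\qquad \mu_1=\frac{\mu\ep}{8(\Sigma+\ep)},\qquad w_n(x)=e^{-\mu_1\min(|x|,L_n)} .
\]
For $|x|\ge L_n$, the right side of \eqref{E:contra} is at most $(M+1)e^{-(\Sigma+\ep)/\beta_n}$. By Lemma \ref{L:up}, the solution extends there to height $\Sigma+\frac\ep2$, and
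\begin{equation}\label{E:far}
|Z_n-1|+|R_n-1|+|A_n-1|\le Ce^{-\ep/(4\beta_n)}=Ce^{-2\mu_1L_n}.
\end{equation}

Call a closed region above the real axis \emph{good} if, for large $n$, the solution $(R_n,A_n)$ continues to it, converges to $(R,A)$ uniformly on its compact subsets, and satisfies $|Z_n-1|\le Cw_n$. The real axis $\{\ell=0\}$ is good by assumption, and the same convergence and bound for $Z_n$ hold in $-2\le y\le0$.

\begin{lemma}\label{L:step}
Suppose $\{\ell\le c'\}$ is good for some $0\le c'<\Sigma$. Let $x_*\ge0$ and
\[
0<c<\min\{c'+\kappa,\ \ell_*(x_*),\ \Sigma+\tfrac\ep4\}.
\]
Then $\{\ell\le c,\ x\ge x_*\}$ and $\{\ell\le c,\ x\le-x_*\}$ are good.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the first region. Choose $\ep_1>0$ so that $c+\ep_1$ satisfies the same upper bound as $c$, and let $\nu=\mu_1/2$. Define a curve $\Gamma$: $y=Y(x)<\sigma$, $x\ge x_*$, by
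\[
\ell(x+iY(x))=c+\ep_1\big(1-e^{-\nu(x-x_*)}\big).
\]
Along $\Gamma$,
\begin{equation}\label{E:asc}
\Im(q\xi_x)=\Im q+Y'\Re q=\ep_1\nu e^{-\nu(x-x_*)}>0 .
\end{equation}
For large $x$, therefore, $Y'$ is positive and comparable to $e^{-\nu x}$, and $Y<\Sigma+\frac\ep2$.

If $\xi$ is on or below $\Gamma$, then by \eqref{E:kappa} the point $\xi-i$ lies in $\{\ell\le c'\}$ or below the real axis. Hence $W_n(\xi)=Z_n(\xi-2i)$ is defined there, converges locally uniformly, and satisfies $|W_n-1|\le Cw_n$. For large $x$ this bound also holds on discs of fixed radius centered on $\Gamma$. So it holds for $W_n'$ and $W_n''$ on that part of $\Gamma$.

We now follow the continuation scheme. Since $\nu<\mu_1$, there is an $L$, independent of $n$, such that Lemma \ref{L:tail} applies on $[L,L_n+1]$ with $w=Ce^{-\mu_1x}$. By \eqref{E:far} we may take $\gamma_1\to0$. Thus on this part of $\Gamma$,
\[
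|A_n-1|\le Ce^{-\mu_1x},\qquad |R_n-W_n\sqrt{A_n}|\le o(1)e^{-\mu_1x}.
\]
Every locally uniform limit of $A_n$ on $\Gamma$ solves \eqref{E:lim} and is $O(e^{-\mu_1x})$. Its difference $d$ from $A$ satisfies
\[
d_x=\big(-i\alpha+O(e^{-\mu_1x})\big)\xi_x\,d .
\]
So $|d(x)|\le C|d(x')|$ for all $x'>x$, and $d=0$. Since the $A_n$ are equicontinuous, $(R_n,A_n)\to(R,A)$ locally uniformly on this part of $\Gamma$.

By \eqref{E:asc}, the rest of $\Gamma$ is descending when traversed from $L$ to $x_*$. Vertical segments traversed downward are descending because $\Re q>0$. Lemma \ref{L:down} about the gravity wave gives existence and convergence over every bounded range of $x$. The same lemma about the uniform flow gives existence and the bound $Cw_n$ for $L\le x\le L_n+1$, if $L$ is large. For larger $x$ we use \eqref{E:far}.
\end{proof}

All these continuations agree with the vertical continuation from the real axis, so they are consistent with one another. Finitely many applications of Lemma \ref{L:step} with $x_*=0$ show that $\{\ell\le c\}$ is good for every $c<\Sigma$. One more application, with $x_*>0$, shows that $(R_n,A_n)\to(R,A)$ locally uniformly in
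\[
\Omega=\big\{0<y<\sigma,\quad \ell(\xi)<\min\{\ell_*(|x|),\ \Sigma+\kappa,\ \Sigma+\tfrac\ep4\}\big\}.
\]
Moreover, $W_n\to W$ uniformly in a full neighborhood of $i\sigma$. Note that $\Omega$ rises \emph{above} the level $\Sigma$ on both sides of the singularity. This is where its uniqueness is used.

\subsection{The inner limit}

Near $i\sigma$ we take $A$ as the independent variable, or equivalently
\[
T=\frac{2W_*}{5\alpha}A^{5/2}.
\]
For the gravity wave, \eqref{E:sqrt} gives $\ell=\Sigma-\Re T+o(|T|)$. On the line $y=\sigma$ we have $\arg T\to\pm\frac{5\pi}8$ as $|x|\to0$. Hence $\ell_*(x)-\Sigma\ge c\,x^{5/4}$ for small $x$, with $c>0$. On the other hand, $|x|$ is comparable to $|T|^{4/5}$ when $\frac\pi4\le|\arg T|\le\frac{5\pi}8$. Consequently there is a small $\vartheta>0$ such that, for all small $T_0$, the sector
\begin{equation}\label{E:sector}
0<|T|<T_0,\qquad |\arg T|<\tfrac\pi2+2\vartheta
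\end{equation}
corresponds to a subset of $\Omega$.

On compact subsets of this sector, $A_n$ can be inverted for large $n$. Write $\xi=\xi_n(T)$ and $R_n/W_n=\sqrt A\,v_n(T)$. Then $v_n\to1$ and $\xi_n\to\xi(T)$ locally uniformly in \eqref{E:sector}. With $q_n=R_n/W_n$, system \eqref{E:sys} gives
\[
\frac{dq_n}{dA}=-\frac{W_nq_n^2(q_n^2-A)}{2\alpha_n\beta_n(1-W_n^2q_n^2)}+\frac{iW_n'q_n^3}{\alpha_n(1-W_n^2q_n^2)},\qquad
\frac{d\xi_n}{dA}=\frac{W_nq_n^2}{i\alpha_n(1-W_n^2q_n^2)} .
\]
As long as $v_n$ is near $1$ and $\xi_n$ is near $i\sigma$, these equations read
\begin{equation}\label{E:v}
\frac{dv_n}{dT}=-\frac{\omega_n}{2\beta_n}v_n^2(v_n^2-1)-\frac{v_n}{5T}+O(|T|^{-1/5}),\qquad \frac{d\xi_n}{dT}=O(|T|^{-1/5}),
\end{equation}
where
\[
\omega_n=\frac{\alpha W_n(\xi_n)}{\alpha_nW_*\big(1-W_n(\xi_n)^2Av_n^2\big)} .
\]

\begin{lemma}\label{L:limit}
For every small $\delta>0$ there exist $K$ and a holomorphic solution of
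\begin{equation}\label{E:inner}
\frac{dv}{d\zeta}=-\frac12v^2(v^2-1)-\frac v{5\zeta}
\end{equation}
on $\{|\zeta|>K,\ |\arg\zeta|<\frac\pi2+\vartheta\}$ with $|v-1|\le\delta$.
\end{lemma}

\begin{proof}
Let $e_0=e^{i(\pi/2+\vartheta)}$, and let $K_1$ be large. Starting from $\frac12T_0e_0$, move inward along the ray to a point $\rho e_0$ with $\rho\ge K_1\beta_n$. Then move in the direction $e^{-i\pi/4}$ until $\arg T=-\frac\pi8$. On the second segment $\frac12\rho\le|T|<2\rho$. On both segments the unit tangent has real part at least $\sin\vartheta$.

While $|v_n-1|\le\delta$, the second equation of \eqref{E:v} keeps $\xi_n$ within $CT_0^{4/5}+o(1)$ of $i\sigma$. So $\omega_n$ is as close to $1$ as we wish, if $T_0$ is small and $n$ is large. With $t$ the arc length, the first equation then gives
\[
\frac d{dt}|v_n-1|\le-\frac{\sin\vartheta}{2\beta_n}|v_n-1|+\frac C{|T|}.
\]
For $K_1$ large, the right side is negative when $|v_n-1|=\delta$. Hence the solution continues, with $|v_n-1|\le\delta$, to the convex set $S_+$ swept out by these paths. In the same way it continues to the mirror image $S_-$.

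On the parts of $S_\pm$ with $\rho\ge\frac14T_0$, both continuations are the solution already obtained in \eqref{E:sector}. Since $S_+\cap S_-$ is connected, they agree on all of it. Thus $v_n$ is holomorphic, with $|v_n-1|\le\delta$, on
\[
2K_1\beta_n<|T|<\tfrac14T_0,\qquad |\arg T|<\tfrac\pi2+\vartheta .
\]
By Montel's theorem, a subsequence of $v_n(\beta_n\zeta)$ converges locally uniformly.

For every small fixed $\rho$, the second equation of \eqref{E:v} shows that $\xi_n(\beta_n\zeta)$ is within $C\rho^{4/5}+o(1)$ of $\xi_n(\rho e_0)$, and hence of $i\sigma$. So $\xi_n(\beta_n\zeta)\to i\sigma$ and $\omega_n\to1$. The limit therefore solves \eqref{E:inner}.
\end{proof}

\subsection{The inner equation}

Equation \eqref{E:inner} contains no parameter and is the same for every gravity wave.

\begin{lemma}\label{L:stokes}
If $\delta$ is small in terms of $\vartheta$, then \eqref{E:inner} has no solution as in Lemma \ref{L:limit}.
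\end{lemma}

\begin{proof}
Suppose $v$ is such a solution. We first show that it is holomorphic at infinity. In terms of $u=v-1$, the equation is $u'=-u+G(u,\zeta)$, where
\[
|G|\le C(|u|^2+|\zeta|^{-1}),\qquad |\partial_uG|\le C(|u|+|\zeta|^{-1}).
\]
Let $U$ be the set of points at distance more than $K_2$ from $[0,\infty)$. For $K_2$ large, the map
\[
u\mapsto\int_0^\infty e^{-t}G\big(u(\zeta-t),\zeta-t\big)\,dt
\]
is a contraction on the holomorphic functions on $U$ bounded by $\delta$. Its fixed point $u_\infty$ is a solution.

The difference $d=u-u_\infty$ satisfies $d'=-(1+O(\delta+|\zeta|^{-1}))d$. On the rays $\arg\zeta=\pm(\frac\pi2+\frac\vartheta2)$ it would therefore grow exponentially unless it vanished. Since it is bounded, it vanishes on both rays. Outside a large disc, the intersection of $U$ with the sector has two components, each containing the end of one ray. Hence $u$ and $u_\infty$ combine into a bounded, single-valued holomorphic function near $\infty$. So $v$ is a convergent power series in $1/\zeta$, and $v(\infty)=1$ by the equation.

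We now change variables so as to exhibit a sign. Put $b=(5\zeta/2)^{2/5}$ and $Q=b^{1/2}v$. Then
\[
\frac{dQ}{db}=-\frac12Q^2(Q^2-b).
\]
Define $t=\int Q^2db$ by termwise integration. No logarithm occurs, so $t$ equals $\frac12b^2$ times a convergent series in $b^{-5/2}$ with constant term $1$. Inverting this relation gives
\[
Q=(2t)^{1/4}(1-s),\qquad s=\sum_{j\ge1}s_jt^{-5j/4},
\]
and the series $s$ converges for large $t$. From $2Q_t=b-Q^2$ and $b_t=Q^{-2}$ we obtain
\[
2Q_{tt}+(Q^2)_t=Q^{-2}.
\]
Let $[\,\cdot\,]_j$ denote the coefficient of $t^{-5j/4}$, and set $s_0=-1$. Comparing coefficients gives, for $j\ge1$,
\[
(5j-4)s_j=\frac{2^{3/4}}8(5j-6)(5j-2)s_{j-1}+\Big(\frac{5j}2-1\Big)[s^2]_j+\sum_{l\ge2}(l+1)[s^l]_j .
\]
Thus $s_1=3\cdot2^{3/4}/8>0$. By induction, all $s_j$ with $j\geq1$ are positive, and
\[
s_j\ge\tfrac18(5j-6)s_{j-1}\qquad(j\ge2).
\]
So the series diverges, a contradiction.
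\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ripple}]
If the theorem failed, there would be a sequence satisfying \eqref{E:contra}. Lemmas \ref{L:limit} and \ref{L:stokes} would then contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $\mu<\lambda(\alpha_0)$, and let $\delta_2$ be as in Proposition \ref{P:unif}. Choose $L$ so that $|Z_0-1|\le\frac12\delta_2$ for $|x|\ge L$. If $\delta\le\frac12\delta_2$, the proposition applies on both half-lines to every solitary wave satisfying \eqref{E:near}. Such a wave therefore satisfies \eqref{E:loc} with $a=0$ and a fixed $M$. For small $\delta$ this contradicts Theorem \ref{T:ripple}.
\end{proof}

\section{Appendix}

We recover the small solitary gravity waves of \cite{FH54,Be77} by an iteration that preserves the sign of the Fourier transform. Small solitary waves are unique up to translation \cite{Mi88}, so these are the classical ones. The scaling argument is in the manner of \cite{FP99}, and the iteration is related to Petviashvili's method \cite{PS04}.

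\begin{lemma}\label{L:small}
For small $\varepsilon>0$ and $\alpha=1-\varepsilon^2$ there is a continuous curve of waves in $\mathcal G$ with
\[
\eta(x)=\varepsilon^2\operatorname{sech}^2\big(\tfrac{\sqrt3}2\varepsilon x\big)+o(\varepsilon^2),\qquad \wh\eta\ge0 .
\]
\end{lemma}

\begin{proof}
Regard $f$ and $\eta$ as functions of $\tau$ through the last two equations of \eqref{E:cone}. The first equation becomes
\[
\Big(1-\alpha\frac{\tanh D}D\Big)\tau=\mathcal N(\tau):=\alpha\frac{\sinh D}D(e^f-1-f)-\tfrac12\log(1-2\alpha\eta)-\alpha\eta .
\]
The map $\mathcal N$ is a series of multilinear Fourier multipliers, of degree $j\ge2$, with nonnegative symbols bounded by $C^j$. The quadratic symbol is
\[
B(k,l)=\alpha\frac{\tanh k+\tanh l}{2(k+l)}+\alpha^2\frac{\tanh k\tanh l}{kl}=\frac32+O\big(\varepsilon^2+\min(1,|k|+|l|)\big).
\]
Set $\tau(x)=\varepsilon^2u(\sqrt3\varepsilon x)$ and invert the operator on the left. This gives a fixed point equation $u=\mathcal T_\varepsilon(u)$. We consider it in the Banach algebra of real even functions with norm $\int(1+|k|)|\wh u|\,dk$. The map $\mathcal T_\varepsilon$ preserves the closed cone $\{\wh u\ge0\}$.

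The scaled inverse has the symbol
\[
\varepsilon^2\Big(1-\alpha\frac{\tanh\sqrt3\varepsilon k}{\sqrt3\varepsilon k}\Big)^{-1}\le C\Big(\frac1{1+k^2}+\varepsilon^2\Big),
\]
which converges uniformly to $(1+k^2)^{-1}$. Together with the estimate on $B$, this shows that $\mathcal T_\varepsilon$ converges, in $C^1$ on bounded sets, to
\[
\mathcal T_0(u)=\tfrac32(1-\partial_x^2)^{-1}u^2 .
\]

The map $\mathcal T_0$ fixes $u_0=\operatorname{sech}^2(x/2)$, and $\wh{u_0}>0$. The derivative $3(1-\partial_x^2)^{-1}u_0$ is compact. Its nonzero eigenvalues are given by the P\"oschl--Teller equation. On even functions they are
\[
\frac{12}{j(j+1)},\qquad j=2,4,6,\dots
\]
So $u_0$ is a hyperbolic fixed point. It has the single unstable eigenvalue $2$, with eigenvector $u_0$, and its local stable manifold is a hypersurface transverse to the ray $\{tu_0:t>0\}$.

For small $\varepsilon$, the map $\mathcal T_\varepsilon$ has a nearby fixed point $u_\varepsilon$, continuous in $\varepsilon$, whose local stable manifold still meets this ray. The iterates of the intersection point remain in the cone and converge to $u_\varepsilon$. Hence $\wh{u_\varepsilon}\ge0$. Then $Z(\xi)=e^{f(\xi+i)}$ is the required wave, and $\wh\eta\ge0$ by \eqref{E:cone}.
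\end{proof}

\begin{thebibliography}{99}
\bibitem{AK89} C. J. Amick and K. Kirchg\"assner, A theory of solitary water-waves in the presence of surface tension, \emph{Arch. Rational Mech. Anal.} 105 (1989).
\bibitem{AM91} C. J. Amick and J. B. McLeod, A singular perturbation problem in water waves, \emph{Stability Appl. Anal. Contin. Media} 1 (1991).
\bibitem{AT81} C. J. Amick and J. F. Toland, On solitary water-waves of finite amplitude, \emph{Arch. Rational Mech. Anal.} 76 (1981).
\bibitem{BGP} I. Baldom\'a, M. Guardia and D. E. Pelinovsky, On a countable sequence of homoclinic orbits arising near a saddle-center point, \emph{Comm. Math. Phys.} (2025).
\bibitem{BGLP} R. Barrio, V. Gelfreich, J. T. L\'azaro and J. R. Pacha, Singularly embedded solitons and Stokes phenomenon in the fifth order KdV equation, arXiv:2611.18102.
\bibitem{Be77} J. T. Beale, The existence of solitary water waves, \emph{Comm. Pure Appl. Math.} 30 (1977).
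\bibitem{Be91} J. T. Beale, Exact solitary water waves with capillary ripples at infinity, \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{CVL02} A. R. Champneys, J.-M. Vanden-Broeck and G. J. Lord, Do true elevation gravity--capillary solitary waves exist? A numerical investigation, \emph{J. Fluid Mech.} 454 (2002).
\bibitem{CV02} S. J. Chapman and J.-M. Vanden-Broeck, Exponential asymptotics and capillary waves, \emph{SIAM J. Appl. Math.} 62 (2002).
\bibitem{CS88} W. Craig and P. Sternberg, Symmetry of solitary waves, \emph{Comm. Partial Differential Equations} 13 (1988).
\bibitem{Fe79} N. Fenichel, Geometric singular perturbation theory for ordinary differential equations, \emph{J. Differential Equations} 31 (1979).
\bibitem{FH54} K. O. Friedrichs and D. H. Hyers, The existence of solitary waves, \emph{Comm. Pure Appl. Math.} 7 (1954).
\bibitem{FP99} G. Friesecke and R. L. Pego, Solitary waves on FPU lattices I, \emph{Nonlinearity} 12 (1999).
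\bibitem{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting, \emph{Invent. Math.} (2025).
\bibitem{Gr73} M. A. Grant, The singularity at the crest of a finite amplitude progressive Stokes wave, \emph{J. Fluid Mech.} 59 (1973).
\bibitem{HM89} J. M. Hammersley and G. Mazzarino, Computational aspects of some autonomous differential equations, \emph{Proc. Roy. Soc. London A} 424 (1989).
\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, No pure capillary solitary waves exist in 2D finite depth, arXiv:2104.07845.
\bibitem{IK92} G. Iooss and K. Kirchg\"assner, Water waves for small surface tension: an approach via normal form, \emph{Proc. Roy. Soc. Edinburgh A} 122 (1992).
\bibitem{KS91} M. D. Kruskal and H. Segur, Asymptotics beyond all orders in a model of crystal growth, \emph{Stud. Appl. Math.} 85 (1991).
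\bibitem{Le52} H. Lewy, A note on harmonic functions and a hydrodynamical application, \emph{Proc. Amer. Math. Soc.} 3 (1952).
\bibitem{Lo00} E. Lombardi, \emph{Oscillatory Integrals and Phenomena Beyond all Algebraic Orders}, Lecture Notes in Math. 1741, Springer, 2000.
\bibitem{LH63} M. S. Longuet-Higgins, The generation of capillary waves by steep gravity waves, \emph{J. Fluid Mech.} 16 (1963).
\bibitem{LZ} N. Lu and C. Zeng, Normally elliptic singular perturbations and persistence of homoclinic orbits, arXiv preprint, 2010.
\bibitem{Lu70} E. Lukacs, \emph{Characteristic Functions}, 2nd ed., Griffin, 1970.
\bibitem{Mi88} A. Mielke, Reduction of quasilinear elliptic equations in cylindrical domains with applications, \emph{Math. Methods Appl. Sci.} 10 (1988).
\bibitem{PS04} D. E. Pelinovsky and Yu. A. Stepanyants, Convergence of Petviashvili's iteration method for numerical approximation of stationary solutions of nonlinear wave equations, \emph{SIAM J. Numer. Anal.} 42 (2004).
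\bibitem{PT02} P. I. Plotnikov and J. F. Toland, The Fourier coefficients of Stokes' waves, in \emph{Nonlinear Problems in Mathematical Physics and Related Topics I}, Kluwer/Plenum, 2002.
\bibitem{ST22} J. Shelton and P. H. Trinh, Exponential asymptotics for steady parasitic capillary ripples on steep gravity waves, \emph{J. Fluid Mech.} 939 (2022).
\bibitem{Su91} S. M. Sun, Existence of a generalized solitary wave solution for water with positive Bond number less than $1/3$, \emph{J. Math. Anal. Appl.} 156 (1991).
\bibitem{Su99} S. M. Sun, Non-existence of truly solitary waves in water with small surface tension, \emph{Proc. Roy. Soc. London A} 455 (1999).
\bibitem{SS93} S. M. Sun and M. C. Shen, Exponentially small estimate for the amplitude of capillary ripples of a generalized solitary wave, \emph{J. Math. Anal. Appl.} 172 (1993).
\end{thebibliography}

\end{document}
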